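\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{introtheorem}{Theorem}
\renewcommand{\theintrotheorem}{\Alph{introtheorem}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\Qbar}{\overline{\mathbb{Q}}}
\newcommand{\Bp}{B_{p,\infty}}
\newcommand{\pp}{\mathfrak{p}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\GSp}{GSp}
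\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Fr}{Fr}
\DeclareMathOperator{\tr}{tr}

\begin{document}

\title[Half twists and the open image theorem]{Half twists of abelian varieties and the open image theorem in characteristic $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every prime $p$, we determine the dimensions $g$ in which an abelian variety with geometric endomorphism ring $\Z$, over a finitely generated field of characteristic $p$, must have open $\ell$-adic Galois image in $\GSp_{2g}$. The exceptions are $4$, $7$, $10$, $16$ and the products $ab$ with $a\ge3$ and $b\ge6$. In particular, Serre's open image theorem for odd $g$ fails in characteristic $p$, first for $g=7$. The new counterexamples come from an existence theorem: a tensor product of cohomology groups of abelian varieties, twisted to weight one, occurs in the first cohomology of an abelian variety if and only if its slopes lie in $[0,1]$. A Brauer class, which is zero or the class of the quaternion algebra ramified at $p$ and $\infty$, gives the exact dimension of the examples.
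\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Does the absence of endomorphisms force an abelian variety to have large monodromy? Let $A$ be an abelian variety of dimension $g$ over a finitely generated field, and suppose that its only geometric endomorphisms are the integers. In characteristic zero, the $\ell$-adic Galois image is then open in $\GSp_{2g}(\Q_\ell)$ for all odd $g$, by Serre, and for all $g$ outside a set of density zero, by Pink. We settle the same question in characteristic $p$. The image can fail to be open exactly when $g$ belongs to
\begin{equation}\label{eq:E}
 \mathcal E=\{4,7,10,16\}\cup\{ab : a\ge3,\ b\ge6\}.
\end{equation}
This set has density one and does not depend on $p$.

The difference comes from slopes. The Hodge numbers of a nonzero weight-one structure are spread over an interval of length one, but the slopes of an abelian variety can lie close to $\frac12$. A tensor product of such varieties, twisted by a power of the square root of the Tate object, then has the slopes of an abelian variety, and we show that it comes from one. A Brauer class controls both directions of \eqref{eq:E}. Its invariants away from $p$ give the dimension of the new variety, and its invariants above $p$ limit how close to $\frac12$ the slopes can be.

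\subsection{Monodromy groups, slopes and the half twist}

Throughout, $F$ is a finitely generated field of characteristic $p$, and $\ell\ne p$ is a prime. For an abelian variety $A$ of dimension $g$ over $F$, put $H^k_\ell(A)=H^k(A_{\overline F},\Q_\ell)$. We write $\End(A)$ for the ring of endomorphisms over $\overline F$, and $\End^0(A)=\End(A)\otimes\Q$. The quaternion algebra over $\Q$ ramified exactly at $p$ and $\infty$ is $\Bp$.

\begin{definition}
The variety $A$ has \emph{full monodromy} at $\ell$ if the Galois image in $\mathrm{GL}(H^1_\ell(A))$ is Zariski dense in $\GSp_{2g}$, or equivalently open in $\GSp_{2g}(\Q_\ell)$.
\end{definition}

Write the slopes of the $p$-divisible group of $A_{\overline F}$ as $\frac12+a_1(A)\ge\dots\ge\frac12+a_{2g}(A)$. They lie in $[0,1]$ and are symmetric about $\frac12$, and a slope $\lambda$ of multiplicity $h$ satisfies $h\lambda\in\Z$. For $1\le k\le g$ put
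\[
 e_k(A)=a_1(A)+\dots+a_k(A),
\]
so that the extreme slopes of $H^k(A)$ are $\frac k2\pm e_k(A)$.

\begin{definition}
Suppose that $F\supseteq\F_{p^2}$. The \emph{half twist} is the twist by the character $\Q_\ell(\frac12)$ of $\Gal(\overline\F_p/\F_{p^2})$ that sends the geometric Frobenius element to $p^{-1}$.
\end{definition}

A supersingular elliptic curve has first cohomology $\Q_\ell(-\frac12)^{\oplus2}$ over a large enough finite field.

\subsection{History}

Over number fields, Serre proved that $\End(A)=\Z$ implies full monodromy when $g$ is odd or $g=2,6$ \cite{Ser85}. Pink extended this to all $g$ such that $2g$ is neither a $k$-th power nor $\binom{2k}{k}$ for an odd $k>1$ \cite[Theorem~5.14]{Pin98}. The first excluded values are $4$, $10$ and $16$, and the example for $g=4$ is Mumford's \cite{Mum69}. The proofs rest on a cocharacter with weights $0$ and $1$.

In characteristic $p$, the slopes provide such a cocharacter when $A$ is ordinary. For that case see Zarhin \cite{Zar84} and the recent work of Jiang \cite{Jia25}. Beyond it, Oort found endomorphism algebras with no counterpart in characteristic zero \cite{Oor88}, and Broe and Jiang compare endomorphism algebras with slopes in dimension four \cite{BJ26}. The closest earlier work is that of B\"ultel \cite{Bul05}, who realized every faithful representation of a semisimple group inside the monodromy representation of an abelian scheme. His abelian schemes have an action of a CM field, so they do not decide the case $\End(A)=\Z$. We know of no earlier proof or counterexample for Serre's statement in characteristic $p$.

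Drinfeld asked whether an irreducible local system of weight one whose Frobenius eigenvalues are algebraic integers always occurs in the first cohomology of a family of abelian varieties \cite[\S1]{Dri12}. Over a finite field this is Honda's theorem, and Krishnamoorthy and P\'al treat systems of rank two \cite{KP22}.

Xu recently studied Brauer classes of representations of $p$-adic division algebras and of their Langlands parameters \cite{Xu26}. In the cases computed there, a twist by $|\cdot|^{-(n-1)/2}$ leads to the class $(n-1)[\Bp]$, and the invariant above $p$ is explained as a slope multiplied by a local degree. These two ideas are our starting point, although no theorem of \cite{Xu26} is used below.

\subsection{A first example}

\begin{example}\label{ex:seven}
Let $A$ be an abelian threefold with $\End(A)=\Z$ and slopes $\frac13$ and $\frac23$. The primitive part $U_\ell$ of $H^3_\ell(A)(1)$ has dimension $14$, weight one and slopes $0,\frac13,\frac23,1$. We show in \S\ref{subsec:new} that, over a finite extension of $F$,
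\[
 U_\ell\cong H^1_\ell(B)
\]
for an abelian variety $B$ of dimension $7$ with $\End(B)=\Z$. Its monodromy is $\Sp_6$ up to scalars, in the third fundamental representation. The Frobenius eigenvalues of $A$ occur among those of $B$, so no good reduction of $B$ over a finite field is simple.
\end{example}

\subsection{Results}

\begin{introtheorem}\label{thm:A}
Let $p$ be a prime and $g\ge1$.
\begin{enumerate}
\item[(i)] If $g\notin\mathcal E$, then every abelian variety $A$ of dimension $g$ with $\End(A)=\Z$, over a finitely generated field of characteristic $p$, has full monodromy at every $\ell\ne p$.
\item[(ii)] If $g\in\mathcal E$, then there is such an abelian variety that has full monodromy at no $\ell\neq p$.
\end{enumerate}
\end{introtheorem}

The dimensions in (i) are $1,8,9,12,15,20,25$, the primes other than $7$, and the doubles of primes other than $4$ and $10$. So Serre's theorem survives for an odd $g$ exactly when $g\in\{1,9,15,25\}$ or $g$ is a prime other than $7$.

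The second theorem answers Drinfeld's question for tensor products of cohomology groups of abelian varieties.

\begin{introtheorem}\label{thm:B}
Let $A_1,\dots,A_s$ be abelian varieties over $F$, let $1\le k_i\le\dim A_i$, and put $k=\sum k_i$. If $k$ is even, assume that $F\supseteq\F_{p^2}$. Put
\[
 T_\ell=\Bigl(\bigotimes_{i=1}^s H^{k_i}_\ell(A_i)\Bigr)\Bigl(\frac{k-1}2\Bigr).
\]
There is an abelian variety $B$ over $F$ such that $T_\ell$ is a direct summand of $H^1_\ell(B)$ for all $\ell\ne p$ if and only if
\begin{equation}\label{eq:slope}
 \sum_{i=1}^s e_{k_i}(A_i)\le\tfrac12 .
\end{equation}
\end{introtheorem}

\subsection{Method and open questions}

To prove Theorem~\ref{thm:B}, we tensor each $A_i$ with a large CM field $K$ and lift the result, up to isogeny, to characteristic zero. Condition \eqref{eq:slope} lets us choose the signatures of the lifts so that their tensor product over $K$, suitably twisted, has Hodge types $(1,0)$ and $(0,1)$. We then reduce the corresponding abelian variety modulo $p$.

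Hodge structures of this shape appear in the classification of symplectic embeddings \cite[\S2.3]{Del79} and in van Geemen's half twists \cite{vG01}, and B\"ultel used them in characteristic $p$ \cite{Bul05}. What we add is that the construction applies to arbitrary given abelian varieties, and that a Brauer class removes the auxiliary field $K$ afterwards. We obtain isomorphisms of Galois representations, and we do not prove that they are induced by algebraic cycles.

\subsection{Organization}

Section~\ref{sec:brauer} contains the two computations of Brauer classes. Section~\ref{sec:tensor} proves Theorem~\ref{thm:B}. Sections~\ref{sec:full} and~\ref{sec:counter} prove parts (i) and (ii) of Theorem~\ref{thm:A}, and Section~\ref{sec:questions} states two questions. The appendices prove a lemma on symplectic representations and a lemma on deformations.

\section{Brauer classes of Tate modules and of isocrystals}\label{sec:brauer}

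This section gives the two tools behind Theorem~\ref{thm:A}. The first computes a Brauer class over $\Q$ from its invariants away from $p$. The second turns the vanishing of a class above $p$ into a bound on slopes.

\subsection{The class of a summand}

\begin{theorem}[Zarhin, Mori; see {\cite[XII, Theorem~2.5]{MB85}} and \cite{Zar14}]\label{thm:ZM}
Let $A$ be an abelian variety over $F$ whose endomorphisms are all defined over $F$. The Galois representation $H^1_\ell(A)$ is semisimple, and its commutant is $\End^0(A)^{\mathrm{op}}\otimes\Q_\ell$.
\end{theorem}

Call a Galois representation \emph{strongly irreducible} if it is absolutely irreducible on every open subgroup. Call such a representation $U$ \emph{symplectic} or \emph{orthogonal} if it has a nonzero equivariant pairing $U\times U\to\Q_\ell(-1)$ that is alternating or symmetric. By Schur's lemma it cannot be both.

If $\End^0(A)=\Q$, then $H^1_\ell(A)$ is strongly irreducible and symplectic. If $\End^0(A)=\Bp$, then after a finite extension of $F$
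\begin{equation}\label{eq:typeIII}
 H^1_\ell(A)=\Q_\ell^2\otimes U_\ell,\qquad U_\ell\text{ strongly irreducible and orthogonal}.
\end{equation}
Indeed, the Rosati involution is the canonical involution of $\Bp$, which is adjoint to the alternating form on $\Q_\ell^2$. So the polarization is the product of this form and a symmetric form on $U_\ell$.

A \emph{compatible system} is a family $(U_\ell)_{\ell\neq p}$ of Galois representations over the fields $\Q_\ell$, unramified on a common normal model of $F$, whose Frobenius traces at closed points are rational and independent of $\ell$.

\begin{proposition}\label{prop:class}
Let $(U_\ell)$ be a compatible system. Suppose that, for one $\ell$, the representation $U_\ell$ is strongly irreducible and occurs in the first cohomology of an abelian variety. Then over a finite extension of $F$ there is an abelian variety $B$ such that one of the following holds.
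\begin{enumerate}
\item[(i)] $U_\ell$ is symplectic, $\End^0(B)=\Q$ and $H^1_\ell(B)\cong U_\ell$.
\item[(ii)] $U_\ell$ is orthogonal, $\End^0(B)=\Bp$ and $H^1_\ell(B)\cong U_\ell^{\oplus2}$.
\end{enumerate}
\end{proposition}

\begin{proof}
After a finite extension, $U_\ell$ occurs in $H^1_\ell(B)$ for a geometrically simple $B$ whose endomorphisms are defined over $F$. Let $\Delta=\End^0(B)$ have centre $Z$ and degree $t$ over $Z$. By Theorem~\ref{thm:ZM},
\[
 H^1_\ell(B)\otimes\Qbar_\ell=\bigoplus_{\rho\colon Z\to\Qbar_\ell}U_\rho^{\oplus t},
\]
with the $U_\rho$ irreducible and pairwise nonisomorphic. For a closed point $x$ of good reduction and $z\in Z$, the trace of $z\Fr_x$ on $H^1_\ell(B)$ is rational. Hence there is $z_x\in Z$ with $\tr(\Fr_x\mid U_\rho)=\rho(z_x)$ for all $\rho$. One $U_\rho$ has rational traces, so $z_x\in\Q$ for all $x$. By the Chebotarev theorem all $U_\rho$ are isomorphic, and therefore $Z=\Q$.

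The same theorem gives $H^1_{\ell'}(B)\cong(U_{\ell'}^{\mathrm{ss}})^{\oplus t}$ for every $\ell'\ne p$. The commutant $\Delta^{\mathrm{op}}\otimes\Q_{\ell'}$ has dimension $t^2$ and contains $M_t(\Q_{\ell'})$, so it is split. Thus $\Delta$ is unramified outside $p$ and $\infty$. Its invariants add up to zero, so $\Delta$ is $\Q$ or $\Bp$, and the remarks around \eqref{eq:typeIII} distinguish the two cases.
\end{proof}

\begin{remark}
Write $o(U)=[\Delta]$. Since the signs of pairings multiply, systems $U_1,\dots,U_n$ and $U=(U_1\otimes\dots\otimes U_n)(\frac{n-1}2)$ that satisfy the hypotheses of Proposition~\ref{prop:class} obey
\[
 o(U)=o(U_1)+\dots+o(U_n)+(n-1)[\Bp].
\]
The last term is the one that appears in \cite{Xu26}.
\end{remark}

\subsection{The class of an isocrystal}

Let $S$ be a smooth connected curve over $\F_p$. The overconvergent $F$-isocrystals on $S$, for the absolute Frobenius, form a $\Q_p$-linear Tannakian category. Let $\mathcal U$ be an irreducible object with coefficients in $\Qbar_p$. Its \emph{field of rationality} $K_{\mathcal U}$ is the finite extension of $\Q_p$ fixed by the stabilizer of its isomorphism class in $\Gal(\Qbar_p/\Q_p)$. Its \emph{slopes} at a closed point $x$, with residue field of order $q_x$, are the numbers $v_p(\alpha)/v_p(q_x)$ for the Frobenius eigenvalues $\alpha$.

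\begin{proposition}\label{prop:integral}
Suppose that $\Hom(1,\mathcal U^{\otimes n})$ has dimension one for $n=2$ and for some odd $n$. If $\sigma$ is the sum of the positive slopes of $\mathcal U$ at a closed point, then $[K_{\mathcal U}:\Q_p]\,\sigma\in\Z$.
\end{proposition}

\begin{proof}
There is a simple object $\mathcal N$ with coefficients in $K_{\mathcal U}$ that becomes $\mathcal U^{\oplus t}$ over $\Qbar_p$, and $\Delta=\End(\mathcal N)$ is a central division algebra of degree $t$ over $K_{\mathcal U}$. For both values of $n$, the algebra $\Delta^{\otimes n}$ has degree $t^n$ and acts on $\Hom(1,\mathcal N^{\otimes n})$, which has dimension $t^n$. So $n[\Delta]=0$ for both, and $t=1$.

Forget the coefficients of $\mathcal N$. Its slopes are those of $\mathcal U$, each repeated $[K_{\mathcal U}:\Q_p]$ times, and the vertices of its Newton polygon are integral.
\end{proof}

\section{Half twists of tensor products}\label{sec:tensor}

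This section proves Theorem~\ref{thm:B}. We lift with prescribed signatures in \S\ref{subsec:lift}, pass through Hodge theory in \S\ref{subsec:hodge}, and choose the signatures in \S\ref{subsec:choice}.

Fix an even integer $r$ with $r\,a_m(A_i)\in\Z$ for all $i$ and $m$. Let $K$ be the compositum of a totally real field of degree $r$ in which $p$ is inert and an imaginary quadratic field in which $p$ splits. Then $p\OO_K=\pp\bar\pp$, and $K_\pp$ is unramified of degree $r$ over $\Q_p$. Let $W=W(\overline F)$ be the ring of Witt vectors, and let $\Sigma$ be the set of the $r$ embeddings $\OO_K\to W$ that induce $\pp$. Every embedding of $K$ lies in $\Sigma$ or is the conjugate of an element of $\Sigma$. We write $1_\Phi$ for the indicator function of a subset $\Phi\subseteq\Sigma$.

\subsection{Lifts with prescribed signature}\label{subsec:lift}

\begin{lemma}\label{lem:lift}
Let $A$ be an abelian variety over $\overline F$ with slopes $\lambda_1,\dots,\lambda_{2g}$, and let $\Phi_1,\dots,\Phi_{2g}\subseteq\Sigma$ satisfy $|\Phi_m|=r\lambda_m$. There is an abelian scheme $\mathcal A$ over $W$ with an action of $\OO_K$ such that
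\begin{enumerate}
\item[(i)] its special fibre is $K$-linearly isogenous to $A\otimes_\Z\OO_K$, and
\item[(ii)] for $\sigma\in\Sigma$, the $\sigma$-eigenspace of $\Lie\mathcal A$ has rank $\sum_m1_{\Phi_m}(\sigma)$.
\end{enumerate}
\end{lemma}

\begin{proof}
A polarization of $A$ and the form $\mathrm{Tr}_{K/\Q}(x\bar y)$ give a polarization of $A\otimes\OO_K$ that induces complex conjugation on $K$. The $p$-divisible group of $A\otimes\OO_K$ is a product $X_\pp\times X_{\bar\pp}$, and the polarization gives an isogeny $X_{\bar\pp}\to X_\pp^\vee$. The slopes of $X_\pp$ are the $\lambda_m$, each repeated $r$ times.

For $\Phi\subseteq\Sigma$, there is a $p$-divisible group $Y_\Phi$ of height $r$ over $\overline F$, with an action of $\OO_{K_\pp}$, whose Lie algebra is the sum of the characters in $\Phi$. Its Dieudonn\'e module is a sum of lines indexed by $\Sigma$, which the Frobenius permutes cyclically with factors $1$ or $p$, and its only slope is $|\Phi|/r$. Isocrystals over $\overline F$ with an action of $K_\pp$ are the same as isocrystals for the $r$-th power of Frobenius, so they are classified by their slopes. Hence $X_\pp$ is $\OO_{K_\pp}$-linearly isogenous to $Y=\prod_mY_{\Phi_m}$.

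Changing $A\otimes\OO_K$ by a quasi-isogeny, we obtain an abelian variety with an action of $\OO_K$ whose $p$-divisible group is $Y\times Y^\vee$. It has a polarization that induces a multiple of the tautological pairing on $Y\times Y^\vee$.

Lift $Y$ with its action successively along the square-zero thickenings $W/p^{n+1}\to W/p^n$. By Grothendieck--Messing theory \cite{Mes72}, each step amounts to lifting the Hodge filtration in each $\sigma$-eigenspace, which is always possible. If $\mathcal Y$ is the resulting group over $W$, then $\mathcal Y\times\mathcal Y^\vee$ lifts both the action and the pairing. The Serre--Tate theorem gives a polarized formal abelian scheme, which is algebraic by Grothendieck's existence theorem. Property (ii) can be read on the special fibre.
\end{proof}

\subsection{From Hodge structures to abelian varieties}\label{subsec:hodge}

\begin{proposition}\label{prop:hodge}
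Let $\Phi_0\subseteq\Sigma$ have $r/2$ elements, and let $\Phi_{i,m}\subseteq\Sigma$ have $r(\frac12+a_m(A_i))$ elements. Suppose that, whenever $I_i\subseteq\{1,\dots,2\dim A_i\}$ are subsets with $|I_i|=k_i$, the $k$ symmetric differences
\[
 \Phi_{i,m}\mathbin{\triangle}\Phi_0\qquad(1\le i\le s,\ m\in I_i)
\]
are pairwise disjoint. Then over a finite extension of $F$ there is an abelian variety $B$ such that $H^1_\ell(B)$ is a nonzero multiple of $T_\ell$ for all $\ell\ne p$.
\end{proposition}

The disjointness says that at each embedding at most one tensor factor departs from the type $\Phi_0$. The half twist is realized by a lift of a supersingular elliptic curve, of type $\Phi_0$.

\begin{proof}
Let $\mathcal A_i$ be the lift of $A_i$ given by Lemma~\ref{lem:lift}. Let $A_0$ be a supersingular elliptic curve, and let $\mathcal A_0$ be its lift for the two subsets $\Phi_0,\Phi_0$. Put $L=W[1/p]$. Since $\overline F$ is countable, we can identify $\overline L$ with $\C$. Put $H_i=H^1(\mathcal A_i(\C),\Q)$ and
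\begin{equation}\label{eq:H}
 H=\bigotimes_{i=1}^s{\textstyle\bigwedge^{k_i}}H_i\otimes(H_0^\vee)^{\otimes(k-1)},
\end{equation}
where all operations are taken over $K$. This is a direct summand of the same construction over $\Q$, so it is a polarizable Hodge structure of weight one.

Let $\sigma\in\Sigma$. By Lemma~\ref{lem:lift}(ii), the space $H_i\otimes_{K,\sigma}\C$ has a basis of pure vectors with first Hodge indices $1_{\Phi_{i,m}}(\sigma)$. For $i=0$ both indices equal $1_{\Phi_0}(\sigma)$. So the first Hodge indices of $H\otimes_{K,\sigma}\C$ are the numbers
\[
 1_{\Phi_0}(\sigma)+\sum_i\sum_{m\in I_i}\bigl(1_{\Phi_{i,m}}(\sigma)-1_{\Phi_0}(\sigma)\bigr).
\]
At most one term of the double sum is nonzero, so each index is $0$ or $1$. Complex conjugation gives the same conclusion at the other embeddings. Hence $H=H^1(\widetilde B(\C),\Q)$ for a complex abelian variety $\widetilde B$.

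Let $L_0\subset\C$ be a finitely generated field over which $\widetilde B$, the generic fibres of the $\mathcal A_i$ and their actions are defined. By Deligne's theorem, a Hodge class on an abelian variety is absolutely Hodge, and so one open subgroup of the Galois group of $L_0$ fixes all its $\ell$-adic realizations \cite[Proposition~2.9 and Theorem~2.11]{Del82}. After enlarging $L_0$, we may therefore assume that \eqref{eq:H} gives Galois-equivariant isomorphisms for all $\ell$. In particular $H^1_\ell(\widetilde B)$ is unramified over the finite extension $L'=LL_0$ of $L$. So $\widetilde B$ extends to an abelian scheme $\mathcal B$ over the valuation ring $\OO_{L'}$ \cite[Theorem~1]{ST68}.

Choose a finitely generated normal subring $R\subset\OO_{L'}$, whose fraction field contains $L_0$, over which $\mathcal B$, the $\mathcal A_i$ and their actions are defined. Since $R$ is normal, our isomorphisms extend to isomorphisms of local systems on $\Spec R[1/\ell]$. The map $R\to\overline F$ factors through a finite extension $F'$ of $F$. Enlarge $F'$ so that the isogenies of Lemma~\ref{lem:lift}(i) are defined over it and $H^1_\ell(A_0)=\Q_\ell(-\frac12)^{\oplus2}$. Let $B$ be the fibre of $\mathcal B$ over $F'$. The fibre of $\mathcal A_i$ has first cohomology $H^1_\ell(A_i)\otimes_\Q K$, and therefore
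\[
 H^1_\ell(B)\cong (T_\ell\otimes_\Q K)^{\oplus2^{k-1}}.\qedhere
\]
\end{proof}

\subsection{The choice of signatures}\label{subsec:choice}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Spread the $A_i$ out over a model of $F$ on which their Newton polygons are constant. At a closed point, the smallest slope of Frobenius on $T_\ell$ is $\frac12-\sum e_{k_i}(A_i)$. The Frobenius eigenvalues of an abelian variety are algebraic integers, so \eqref{eq:slope} is necessary.

Assume \eqref{eq:slope}. It suffices to find $B$ over a finite extension $F'$. Indeed, a Frobenius twist of $B$ is then defined over the separable closure of $F$ in $F'$ and has the same $\ell$-adic cohomology, and its Weil restriction to $F$ has the required property by Frobenius reciprocity and semisimplicity.

Fix $\Phi_0\subseteq\Sigma$ with $r/2$ elements. For a slope $\frac12+a$, we choose $\Phi_{i,m}$ by adding $ra$ elements to $\Phi_0$ if $a\ge0$, and by removing $r|a|$ elements if $a<0$.

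\emph{First case: $e_{k_i}(A_i)=k_i\,a_1(A_i)$ for every $i$.} The representation $H^{k_i}_\ell(A_i)$ is a summand of $H^1_\ell(A_i)^{\otimes k_i}$. Replacing $A_i$ by a list of $k_i$ copies of it, we may assume that all $k_i=1$, and then $\sum a_1(A_i)\le\frac12$. So there are pairwise disjoint sets $P_i\subseteq\Sigma\setminus\Phi_0$ and pairwise disjoint sets $Q_i\subseteq\Phi_0$ with $|P_i|=|Q_i|=r\,a_1(A_i)$. For $A_i$, add only elements of $P_i$ and remove only elements of $Q_i$. The hypothesis of Proposition~\ref{prop:hodge} then holds.

\emph{Second case: for some $i$, the largest slope of $A_i$ has multiplicity $h<k_i$.} Here $a_1(A_i)>0$ and $h(\frac12+a_1(A_i))\in\Z$, so $h\,a_1(A_i)\ge\frac12$. Since $h+1\le\dim A_i$, we also have $a_{h+1}(A_i)\ge0$. Now \eqref{eq:slope} forces $h\,a_1(A_i)=\frac12$ and $a_{h+1}(A_i)=0$, and it forces all other $A_j$ to be supersingular. Altogether we must add $r/2$ elements and remove $r/2$ elements. We can therefore make all the sets $\Phi_{j,m}\mathbin{\triangle}\Phi_0$ pairwise disjoint, and Proposition~\ref{prop:hodge} applies again.
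\end{proof}

\section{The dimensions with full monodromy}\label{sec:full}

This section proves Theorem~\ref{thm:A}(i). Proposition~\ref{prop:integral} shows that a simple factor of type $A_1$ or $C_2$ leaves no room for the slopes of any other kind of factor. The remaining possibilities are controlled by their dimensions.

Let $A$ have dimension $g$ and $\End(A)=\Z$, and fix $\ell$. The field $F$ is infinite, since abelian varieties over finite fields have complex multiplication. The Frattini subgroup of a compact $\ell$-adic Lie group is open, and $\F_p(t)$ is Hilbertian. So $A$ has a specialization to a global function field with the same $\ell$-adic image \cite[\S10.6]{Ser89}. We may thus assume that $A$ is an abelian scheme over a smooth curve $S$ over $\F_{p^2}$.

After passing to a finite cover, the monodromy group $H$ of
\[
 V=H^1_\ell(A)(\tfrac12)\otimes\Qbar_\ell
\]
is a connected subgroup of $\Sp(V)$. It acts irreducibly by Theorem~\ref{thm:ZM}, so it is semisimple, and $A$ has full monodromy if and only if $H=\Sp(V)$. Let $H_i$, for $i\in I$, be the simple factors of its simply connected cover. Then $V=\bigotimes V_i$, where $V_i$ is a nontrivial self-dual irreducible representation of $H_i$.

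\subsection{Factors of type $A_1$ and $C_2$}

Fix embeddings of $\Qbar$ into $\Qbar_\ell$ and $\Qbar_p$. We use the theorems on companions of Lafforgue \cite[Th\'eor\`eme~VII.6]{Laf02} and Abe \cite[\S4]{Abe18}. Let $U$ be an irreducible local system on $S$ with determinant of finite order. Then its Frobenius eigenvalues are algebraic, and there is an irreducible overconvergent $F$-isocrystal with the same eigenvalues. For each $\gamma\in\Gal(\Qbar/\Q)$, there is also an irreducible local system $U^\gamma$ with the $\gamma$-conjugate eigenvalues. Semisimple objects of either kind are determined by their Frobenius eigenvalues, so these constructions respect direct sums and tensor products.

Since $V^\gamma\cong V$, the map $U\mapsto U^\gamma$ is an automorphism of the representation semiring of $H$. Every such automorphism is induced by an automorphism of $H$ \cite[Theorem~1.2]{KLV14}. Hence $\Gal(\Qbar/\Q)$ acts on $I$, and the pairs $(H_i,V_i)$ in one orbit are isomorphic. This use of the semiring follows Drinfeld \cite{Dri18}.

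\begin{proposition}\label{prop:small}
If some $H_i$ has type $A_1$ or $C_2$, then $V$ is the tensor product of an odd number of standard representations of factors of that type.
\end{proposition}

\begin{proof}
Let $x$ be a closed point of $S$. Conjugate the semisimple part of $\Fr_x$ into a maximal torus of $H$. The map $\chi\mapsto v_p(\chi(\Fr_x))/v_p(q_x)$ is a rational cocharacter $\nu=(\nu_j)_{j\in I}$, which we may take dominant. Let $w_j$ be the difference between the largest and the smallest weight of $\nu_j$ on $V_j$. The slopes of $V$ lie in $[-\frac12,\frac12]$, so
\begin{equation}\label{eq:width}
 \sum_{j\in I}w_j\le1 .
\end{equation}

We claim that $x$ can be chosen so that every Galois orbit $I'\subseteq I$ contains some $j$ with $\nu_j\ne0$. Suppose that $\nu$ vanishes on $I'$. The eigenvalues of $\Fr_x$ on $\bigoplus_{j\in I'}\Lie H_j$ form a Galois-stable set, so they are units at every place above $p$. They are ratios of Frobenius eigenvalues of $A$, so they have absolute value one at all other places as well. They are therefore roots of unity of degree at most $\dim H$. This confines $\Fr_x$ to a proper closed subset of $H$ that does not depend on $x$. Since $H$ is connected and the Frobenius elements are dense, the claim follows.

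Choose such an $x$, and a factor $H_i$ of type $A_1$ or $C_2$ with $\nu_i\ne0$. Its adjoint group is $\SO_n$ with $n=3$ or $5$. Let $U_i$ be the $n$-dimensional representation of this group, viewed as a representation of $H$, and let $\mathcal U_i$ be its crystalline companion. Both $U_i^{\otimes2}$ and $U_i^{\otimes n}$ have a one-dimensional space of invariants. If $J$ is the orbit of $i$ under $\Gal(\Qbar_p/\Q_p)$, then $[K_{\mathcal U_i}:\Q_p]=|J|$. By Proposition~\ref{prop:integral}, the sum $\sigma>0$ of the positive slopes of $U_i$ satisfies $|J|\,\sigma\ge1$.

In type $A_1$, let $\nu_i$ have weights $\pm c$ on the standard representation, with $c>0$, and let $V_i$ have highest weight $m$. Then $\sigma=2c$ and $w_i=m\sigma$. In type $C_2$, let the weights be $\pm c_1,\pm c_2$ with $c_1\ge c_2\ge0$, and let $V_i$ have highest weight $(m,m')$ with $m\ge m'\ge0$. The nonnegative slopes of $U_i$ are $c_1\pm c_2$ and $0$. So $\sigma=2c_1$ and $w_i=2(mc_1+m'c_2)\ge m\sigma$.

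The group $\Gal(\Qbar_p/\Q_p)$ preserves $v_p$, so $w_j=w_i$ for $j\in J$. Hence $\sum_{j\in J}w_j\ge m$. By \eqref{eq:width}, $m=1$ and $w_j=0$ for $j\notin J$. By the choice of $x$, the set $I$ is a single Galois orbit, so all pairs $(H_j,V_j)$ are isomorphic. Since $V$ is symplectic, $|I|$ is odd and $V_i$ is symplectic. With $m=1$, this leaves only the standard representation.
\end{proof}

\subsection{The remaining groups}

The next lemma is proved in Appendix~\ref{app:symplectic}.

\begin{lemma}\label{lem:dims}
Let $V$ be a symplectic irreducible representation, of dimension $2g$, of a simple group not of type $A_1$ or $C_2$. Suppose that $V$ is not the standard representation of $\Sp_{2g}$. Then either $g\in\{7,10,16,24,28\}$, or $g>25$ and $g>2r$ for every prime divisor $r$ of $g$.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:A}(i)]
Suppose that $H\ne\Sp(V)$. We show that $g\in\mathcal E$.

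If $H$ has a factor of type $A_1$ or $C_2$, then $2g=2^d$ or $4^d$ with $d\ge3$ odd, by Proposition~\ref{prop:small}. So $g$ is $4$, $16$ or a power of two that is at least $32$, and $g\in\mathcal E$.

Otherwise every $V_i$ has dimension at least $6$, since only the types $A_1$ and $C_2$ have smaller nontrivial self-dual irreducible representations. Suppose that $|I|\ge2$. Some $V_i$ is symplectic, of dimension $2a\ge6$, and the product of the others has dimension $b\ge6$. So $g=ab\in\mathcal E$.

If $|I|=1$, apply Lemma~\ref{lem:dims}. The five listed values lie in $\mathcal E$. In the other case, let $a$ be the least divisor of $g$ with $a\ge3$, so that $a$ is a prime or $4$. The conditions on $g$ exclude $g=a$ and $g=2a$. Hence $b=g/a\ge3$, and $b\ge a$ by minimality. Then $b\ge\sqrt g>5$, and $g\in\mathcal E$.
\end{proof}

\section{The counterexamples}\label{sec:counter}

This section proves Theorem~\ref{thm:A}(ii). We first construct a symplectic and an orthogonal system whose slopes are close to $\frac12$. Their tensor products give the dimensions $ab$ and $7$, and the dimensions $4$, $10$ and $16$ come from characteristic zero.

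\subsection{Two building blocks}

Let $A_0$ be a polarized abelian variety over $\overline\F_p$, and let $N$ be its rational Dieudonn\'e module over $L=W(\overline\F_p)[1/p]$. Write $\End_L(N)=\bigoplus_s\mathfrak e_s$, where $\mathfrak e_s$ consists of the maps that shift slopes by $s$. The polarization defines an adjoint $x\mapsto x^*$, which preserves each $\mathfrak e_s$. The following lemma is proved in Appendix~\ref{app:deformation}. Deformations of this kind also appear in \cite{Bul05}.

\begin{lemma}\label{lem:deform}
Let $u\in\bigoplus_{s<0}\mathfrak e_s$ satisfy $u^*=-u$. There is an abelian variety $A$, over a finitely generated field of characteristic $p$, that has the same slopes as $A_0$ and satisfies
\[
 \End^0(A)\cong\{\phi\in\End^0(A_0):\phi u=u\phi\}.
\]
\end{lemma}

\begin{proposition}\label{prop:blocks}
Let $a\ge3$ and $b\ge6$. Over finitely generated fields of characteristic $p$ there are abelian varieties $A_1$ and $A_2$ with
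\begin{align*}
 \dim A_1&=a, & \End^0(A_1)&=\Q, & a_1(A_1)&=\tfrac16,\\
 \dim A_2&=b, & \End^0(A_2)&=\Bp, & a_1(A_2)&=\tfrac13 .
\end{align*}
\end{proposition}

The existence of $A_1$ also follows from Chai's work on Hecke-invariant subvarieties \cite{Cha05}.

\begin{proof}
Let $p$ split as $\pp\bar\pp$ in an imaginary quadratic field $K_1$, and let $\alpha$ generate a positive power of $\pp$. By Honda--Tate theory \cite{Tat68}, the Weil numbers $\alpha\bar\alpha^2$ and $\alpha\bar\alpha^5$ give simple abelian varieties $A'$ and $A''$ over $\overline\F_p$. The first has dimension $3$ and slopes $\frac13,\frac23$. The second has dimension $6$ and slopes $\frac16,\frac56$. The algebra $\End^0(A'')$ has centre $K_1$, and its nonzero invariants are $\frac12\mp\frac13$ at the two places above $p$. It is therefore the product of $\Bp\otimes K_1$ and an algebra of degree $3$, and it contains $\Bp$.

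Let $E$ be a supersingular elliptic curve, and take
\[
 (A_0,D)=(A'\times E^{a-3},\ \Q)\qquad\text{or}\qquad(A_0,D)=(A''\times E^{b-6},\ \Bp).
\]
Choose a polarization whose Rosati involution preserves $D$ \cite[Lemma~9.2]{Kot92}. Let $\mathfrak n$ be the space of $D$-linear $u\in\bigoplus_{s<0}\mathfrak e_s$ with $u^*=-u$. We claim that the centralizer of $\mathfrak n$ in $\End^0(A_0)$ is $D$.

Over $\overline L$, write $N\otimes\overline L=P\otimes Y$, where $P$ is the simple module of $D\otimes\overline L$. As in \eqref{eq:typeIII}, the space $Y$ is symplectic in the first case and orthogonal in the second. The slopes decompose it as $Y_-\oplus Y_0\oplus Y_+$, with $Y_-$ and $Y_+$ isotropic, dual to each other and of dimension $3$. Let $\phi=(\phi_-,\phi_0,\phi_+)$ be a graded endomorphism of $Y$ that commutes with $\mathfrak n$.

The space $\mathfrak n\otimes\overline L$ contains all symmetric, respectively alternating, maps $x\colon Y_+\to Y_-=Y_+^\vee$, and $\phi_-x=x\phi_+$ for each of them. Every line of $Y_+$ is the kernel of such a map, so $\phi_+$ is a scalar $c$. The images of these maps span $Y_-$, so $\phi_-=c$. The space $\mathfrak n\otimes\overline L$ also contains $y-y^*$ for every $y\colon Y_+\to Y_0$, so $\phi_0=c$. Thus the centralizer of $\mathfrak n$ in $\mathfrak e_0\otimes\overline L$ is the image of $D\otimes\overline L$. Since $\End^0(A_0)\otimes\overline L$ embeds into $\mathfrak e_0\otimes\overline L$, the claim follows.

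Each of the countably many elements of $\End^0(A_0)\setminus D$ therefore centralizes only a proper subspace of $\mathfrak n$. The field $L$ is uncountable, so some $u\in\mathfrak n$ lies in none of these subspaces. Apply Lemma~\ref{lem:deform} to this $u$.
\end{proof}

\subsection{The dimensions $ab$ and $7$}\label{subsec:new}

\begin{proof}[Proof of Theorem~\ref{thm:A}(ii) for $g=ab$]
Spread the varieties $A_1$ and $A_2$ of Proposition~\ref{prop:blocks} over geometrically connected normal varieties $S_1$ and $S_2$ over one finite field containing $\F_{p^2}$. We may assume that all their endomorphisms are defined there. Let $F$ be the function field of $S_1\times S_2$. Write $H^1_\ell(A_2)=\Q_\ell^2\otimes U_{2,\ell}$ as in \eqref{eq:typeIII}, and put
\[
 U_\ell=\bigl(H^1_\ell(A_1)\otimes U_{2,\ell}\bigr)(\tfrac12).
\]
This is a compatible system of dimension $2ab$ with an alternating pairing.

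For each factor, the derived group of the connected monodromy group acts absolutely irreducibly. It lies in the geometric monodromy group, because the Galois group of the constant field is abelian. The geometric fundamental group of $S_1\times S_2$ surjects onto the product of those of $S_1$ and $S_2$. Hence $U_\ell$ is strongly irreducible.

Since $e_1(A_1)+e_1(A_2)=\frac16+\frac13=\frac12$, Theorem~\ref{thm:B} shows that $U_\ell$ occurs in the first cohomology of an abelian variety. Proposition~\ref{prop:class} gives $B$ with $\End(B)=\Z$ and $H^1_\ell(B)\cong U_\ell$. As $U_\ell$ is irreducible for every $\ell$, this isomorphism holds for every $\ell$ by the Chebotarev theorem. So $\dim B=ab$, and the monodromy of $B$ lies in the image of $\GSp_{2a}\times\mathrm{GO}_b$, which is a proper subgroup of $\GSp_{2ab}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:A}(ii) for $g=7$, and of Example~\ref{ex:seven}]
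Let $A$ be a threefold as in the example, which exists by Proposition~\ref{prop:blocks} with $a=3$. It has full monodromy by Theorem~\ref{thm:A}(i). The primitive parts $U_\ell$ of $H^3_\ell(A)(1)$ therefore form a strongly irreducible symplectic compatible system of dimension $14$. Since $e_3(A)=3\cdot\frac16=\frac12$, Theorem~\ref{thm:B} and Proposition~\ref{prop:class} give $B$ with $\End(B)=\Z$ and $H^1_\ell(B)\cong U_\ell$ for all $\ell\ne p$. Its monodromy group is a quotient of $\GSp_6$, so it is not full.

Each Frobenius eigenvalue on $H^1_\ell(A)$ occurs twice in $H^3_\ell(A)(1)=H^1_\ell(A)\oplus U_\ell$, and hence occurs in $U_\ell$. By Tate's theorem, the reduction of $A$ is an isogeny factor of the reduction of $B$.
\end{proof}

\subsection{The dimensions $4$, $10$ and $16$}

These examples are reductions of known families, and we only have to keep their monodromy at the given prime $p$.

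\begin{proof}[Proof of Theorem~\ref{thm:A}(ii) for $g=4,10,16$]
Consider a Shimura datum of Hodge type with group $G\subset\GSp(V)$, unramified at $p$. Suppose that $G^{\mathrm{der}}$ is almost $\Q$-simple, acts absolutely irreducibly on $V$, and differs from $\Sp(V)$. At hyperspecial level at $p$, the Shimura variety has a smooth integral model over which the universal abelian scheme extends \cite[Theorem~2.3.8]{Kis10}, \cite{KM16}. At every level prime to $p$, the geometric connected components of the generic and special fibres correspond bijectively \cite[Corollary~4.1.11]{Mad19}.

Applied to the tower of $\ell$-power levels, this shows that the two fibres have the same geometric $\ell$-adic monodromy. On the generic fibre it is the closure of an arithmetic group, which is Zariski dense in $G^{\mathrm{der}}$ by the Borel density theorem. So the abelian variety at a generic point of the special fibre has endomorphism ring $\Z$ and does not have full monodromy.

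It remains to give the data. For $d=3$ or $5$, take a totally real field of degree $d$ unramified at $p$, and the quaternion algebra over it that is ramified exactly at $d-1$ real places. Its corestriction to $\Q$ is split. Mumford's construction \cite[\S4]{Mum69} gives $V$ of dimension $2^d$, and so $g=4$ or $16$.

For $g=10$, take the hermitian form $\langle1,1,1,1,1,-1\rangle$ over an imaginary quadratic field unramified at $p$. The antilinear star operator on the third exterior power commutes with the special unitary group, and its square is $(-1)^3\det=1$. Its fixed space $V$ is symplectic of dimension $20$ over $\Q$. The group $G$ generated by the scalars and by the image of the special unitary group gives a datum of Hodge type, because the signature is $(5,1)$ \cite[\S1.3]{Del79}.
\end{proof}

\section{Questions}\label{sec:questions}

Theorem~\ref{thm:A} determines the exceptional dimensions, but it does not list the groups that occur in them.

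\begin{question}
Which irreducible subgroups of $\Sp_{2g}$ occur as geometric monodromy groups of abelian varieties with endomorphism ring $\Z$ in characteristic $p$? Does $E_7$ occur for $g=28$?
\end{question}

The generalized Tate conjecture predicts more than Theorem~\ref{thm:B} proves. The first open case is Example~\ref{ex:seven}.

\begin{question}
Is the embedding $H^1_\ell(B)\to H^3_\ell(A)(1)$ of Example~\ref{ex:seven} induced by an algebraic cycle on $B\times A$?
\end{question}

\appendix

\section{Proof of Lemma~\ref{lem:dims}}\label{app:symplectic}

We use Weyl's dimension formula in the manner of Gabber's theorem on representations of prime dimension \cite[Theorem~1.6]{Kat90}. For a dominant weight $\lambda$, let $d(\lambda)$ be the dimension of the irreducible representation. Put $N(\lambda)=\langle\lambda+\rho,\theta^\vee\rangle$, where $\theta^\vee$ is the highest coroot. This is the largest factor in the numerator of Weyl's formula, so every prime divisor of $d(\lambda)$ is at most $N(\lambda)$.

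Call $\lambda$ \emph{large} if $d(\lambda)>\max(50,4N(\lambda))$. A large weight gives the second alternative of the lemma. Write $\lambda\ge\mu$ if $\lambda-\mu$ is dominant. By Weyl's formula, both $d$ and $d/N$ are increasing for this order, so a weight above a large weight is large. Raising a coordinate of $\lambda$ from $0$ or $1$ multiplies $d/N$ by at least $\frac32$, as the factor of the corresponding simple coroot shows.

A symplectic highest weight $\lambda$ lies above one of the following fundamental weights \cite[\S7.5 and Table~1]{Bou75}.
\[
\begin{array}{llll}
 \text{type} & \text{weight} & d & N\\ \hline
 A_{2n-1},\ n\ge3\text{ odd} & \varpi_n & \binom{2n}{n} & 2n\\
 B_n,\ n\ge5,\ n\equiv1,2\ (4) & \varpi_n & 2^n & 2n\\
 D_n,\ n\ge6,\ n\equiv2\ (4) & \varpi_{n-1},\ \varpi_n & 2^{n-1} & 2n-2\\
 E_7 & \varpi_7,\ \varpi_2,\ \varpi_5 & 56,\ 912,\ 27664 & 18,\ 19,\ 20\\
 C_n,\ n\ge3 & \varpi_1 & 2n & 2n\\
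 C_n,\ n\ge3 & \varpi_j,\ j\ge3\text{ odd} & \binom{2n}{j}-\binom{2n}{j-2} & 2n+1
\end{array}
\]
For $C_n$ with $n\ge5$, every $\varpi_j$ with $j\ge3$ is large. For $n=5$ the dimensions are $110$, $165$ and $132$, and for $n\ge6$ the Weyl orbit alone has $2^j\binom nj\ge\min(8\binom n3,2^n)$ elements. Apart from $\varpi_1$ for $C_n$, the weights in the table that are not large are therefore those with
\[
 (\text{type},d)=(C_3,14),\ (A_5,20),\ (B_5,32),\ (D_6,32),\ (C_4,48),\ (E_7,56).
\]
These give the five listed values of $g$.

Every weight strictly above one of these is large. For $B_5$, $D_6$, $C_4$ and $E_7$, this follows from the factor $\frac32$. For $A_5$, the weights $\varpi_3+\varpi_i$ have $d\ge105$ and $N=7$. For $C_3$, they have $d=70,126,84$ and $N\le9$.

It remains to treat type $C_n$ when $\lambda\ne\varpi_1$ and no $\varpi_j$ with $j\ge3$ odd occurs in $\lambda$. The coefficient of $\varpi_1$ is then odd, so $\lambda\ge3\varpi_1$ or $\lambda\ge\varpi_1+\varpi_j$ with $j$ even. The weights $3\varpi_1$ and $\varpi_1+\varpi_2$ have $N=2n+2$ and dimensions $\binom{2n+2}3$ and $\frac83n(n^2-1)$, so they are large. For $j\ge4$ and $n\ge5$, the weight $\varpi_j$ is already large. For $C_4$ we have $d(\varpi_4)=42$ and $N(\varpi_4)=9$, so $\varpi_1+\varpi_4$ is large by the factor $\frac32$. \qed

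\section{Proof of Lemma~\ref{lem:deform}}\label{app:deformation}

Let $M\subset N$ be the contravariant Dieudonn\'e module of $A_0$, with Frobenius $\Phi$. Let $R=W(\overline\F_p)[[t]]$, with the Frobenius lift $t\mapsto t^p$. Write $\varphi$ for conjugation by $\Phi$ on $\End(N)$, extended semilinearly to $\End(N)\otimes R$, where tensor products are taken over $W(\overline\F_p)$. Then $\mathfrak e_s$ is the part of slope $s$ for $\varphi$, and $p\varphi$ preserves $\End(M)\otimes R$.

\emph{The deformation.} The operator $u$ is nilpotent. After multiplying it by a power of $p$, we may assume that $u^j/j!\in p\End(M)$ for all $j\ge1$. Put $h=\exp(tu)$, and give $M\otimes R$ the Frobenius $\Phi_t=h\Phi$. It is horizontal for a connection $d+w\,dt$ if and only if
\[
 w=-u+p\,t^{p-1}h\,\varphi(w)\,h^{-1}.
\]
Iteration converges $t$-adically to a solution in $p\End(M)\otimes R$. The connection is congruent to $d$ modulo $p$, so it is topologically quasi-nilpotent, and we obtain a Dieudonn\'e module over $R$. By de Jong's theorem, such modules are anti-equivalent to $p$-divisible groups over $\overline\F_p[[t]]$ \cite[Theorem~4.1.1]{dJ95}. So ours defines a deformation $\mathcal X$ of $A_0[p^\infty]$.

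A linear map between Dieudonn\'e modules over $R$ that commutes with Frobenius is horizontal. Indeed, its covariant derivative is $pt^{p-1}$ times its own Frobenius conjugate, so it is divisible by every power of $t$. Since $u^*=-u$, the operator $h$ preserves the polarization form, and the polarization therefore lifts to $\mathcal X$. The Serre--Tate theorem and Grothendieck's existence theorem give an abelian scheme $\mathcal A$ over $\overline\F_p[[t]]$.

The operator $h$ preserves the increasing slope filtration of $N$ and acts trivially on its graded pieces. So the generic fibre of $\mathcal A$ has the slopes of $A_0$. Its $\ell$-adic Galois action is trivial, so all its geometric endomorphisms are defined over $\overline\F_p((t))$ and extend to $\mathcal A$. Let $A$ be a model of the generic fibre over a finitely generated field.

\emph{The endomorphisms.} By the above, $\End^0(A)$ consists of those $\phi\in\End^0(A_0)$ for which there is $\tilde\phi\in\End(N)\otimes R$ with
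\[
 \tilde\phi(0)=\phi,\qquad\tilde\phi=h\,\varphi(\tilde\phi)\,h^{-1}.
\]
If $\phi$ commutes with $u$, take $\tilde\phi=\phi$.

Otherwise write $u=\sum u_s$ with $u_s\in\mathfrak e_s$, and let $s<0$ be the largest index with $c=[u_s,\phi]\ne0$. Since $\phi\in\mathfrak e_0$, the series $h\phi h^{-1}-\phi$ is congruent to $tc$ modulo terms of slope less than $s$. Suppose that $\tilde\phi$ exists. Then $\psi=\tilde\phi-\phi$ satisfies
\[
 \psi(0)=0,\qquad\psi=(h\phi h^{-1}-\phi)+h\,\varphi(\psi)\,h^{-1}.
\]
By induction on the power of $t$, all coefficients of $\psi$ have slopes at most $s$, and its component in $\mathfrak e_s$ satisfies $\psi_s=tc+\varphi(\psi_s)$. Hence
\[
 \psi_s=\sum_{j\ge0}\varphi^j(c)\,t^{p^j}.
\]
Since $s<0$ and $c\neq0$, these coefficients are unbounded. But the elements of $\End(N)\otimes R$ have bounded coefficients, a contradiction. \qed

\end{document}
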